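\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ini}{\textnormal{in}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Equilibration of aggregation-diffusion equations with weak attraction in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider aggregation-diffusion equations on $\R^d$, $d\ge1$, with diffusion index $m>2$ and a bounded attraction force. Under a mild one-sided condition on $W''$, we prove that every bounded solution with finite second moment converges to the unique steady state. No symmetry or energy condition is imposed on the data, and the force may decay arbitrarily fast. If the force decays at most polynomially and the data are compactly supported, then the support stays bounded and the convergence is exponential. The main step is a uniform-in-time moment bound, obtained from a Lyapunov functional which ignores the internal motion of isolated clusters.
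\end{abstract}

\section{Introduction}

The subject of this paper is the aggregation-diffusion equation
\begin{equation}\label{eq}
\partial_t\rho+\nabla\cdot(\rho u)=\Delta\rho^m,\qquad u=-\nabla W*\rho,\qquad x\in\R^d,
\end{equation}
where $W=W(|x|)$ is attractive, $W'>0$. It models swarming and chemotaxis, and it is the 2-Wasserstein gradient flow of
\[
E[\rho]=\cS[\rho]+\cI[\rho],\qquad \cS[\rho]=\frac1{m-1}\int\rho^m\rd x,\qquad \cI[\rho]=\frac12\int\rho\,(W*\rho)\rd x .
\]
For $m>2$ steady states exist \cite{Bed}, are radially decreasing \cite{CHVY}, and are unique up to translation for a given mass \cite{DYY}. One therefore expects \emph{equilibration}, that is, convergence of every solution to a steady state. The following is known.
\begin{itemize}
\item Kim and Yao \cite{KY} treat radial solutions for the Newtonian potential and certain regularizations of it. Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} treat general solutions for the 2D Newtonian potential, which grows at infinity.
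\item Shu \cite{Shu1} obtained the first result for a general class of \emph{weakly confining} (bounded) potentials. He takes $d=1$, $c(1+r)^{-\alpha}\le W'(r)\le C(1+r)^{-\alpha'}$ with $\alpha'>0$, $W'''$ bounded, and $m>\max\{2,\alpha\}$. The data are even, compactly supported, and below an energy threshold. The conclusion is an algebraic rate for the energy, and convergence of $\rho$ along a sequence of times. In \cite{Shu2} he proves tightness of radial solutions for $d=2$.
\item Deng \cite{Deng2} proves exponential convergence with an explicit rate for $d=1$, $m>2$ and a class of compactly supported data. His potentials are smooth and satisfy $WW'\to\infty$, so they are not weakly confining. His proof uses the spectral gap at the steady state from \cite{Deng1}.
\end{itemize}

For weakly confining potentials the obstacle is \emph{tightness}. The energy does not prevent a solution from breaking into clusters which drift apart, or from shedding ever smaller clusters. In \cite{Shu1}, symmetry and the energy threshold keep some mass near the origin, and $m>\alpha$ makes the attraction of this mass stronger than the pressure in the tail.

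We use a mechanism which needs no such central mass. Attraction decreases $\int\phi\rho$ for every convex $\phi$, a fact already exploited in \cite{Shu1}, while diffusion increases it at the rate $\int\rho^m\Delta\phi$. We let $\phi$ depend on the solution, so that it is affine on each isolated cluster. Elsewhere the pressure is, up to controllable errors, of higher order than the attraction, because $m>2$. This gives uniform moment bounds in every dimension.

Section 2 states the result and Section 3 outlines the proof. Section 4 studies steady and almost steady states. Section 5 completes the moment estimate, Section 6 proves an energy dissipation inequality, and Section 7 finishes the proof. Section 8 lists what remains open.

\section{The main result}

Our assumptions are the following.
\begin{itemize}
\item {\bf (A1)} $W$ is radial and continuous, $W(0)=0$, $W\in C^1(0,\infty)$, and $0<W'(r)\le C$ for $r>0$.
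\item {\bf (A2)} $W\in C^2[1,\infty)$ and $W''(r)\le CrW'(r)$ for $r\ge1$.
\item {\bf (A3)} $m>2$.
\item {\bf (A4)} $\rho_\ini\ge0$ is bounded, with mass $1$ and finite second moment. After a translation, $\int x\rho_\ini=0$.
\end{itemize}
Write
\[
J[f]=\nabla f^m+f\,\nabla W*f,\qquad D[f]=\int_{\{f>0\}}\frac{|J[f]|^2}{f}\rd x .
\]
A \emph{solution} is a bounded nonnegative distributional solution $\rho\in C([0,\infty);L^1)$ of \eqref{eq} with $\rho(0)=\rho_\ini$ and $\rho^m\in L^2_{\rm loc}([0,\infty);H^1)$, for which $E(t)=E[\rho(t)]$ and $D(t)=D[\rho(t)]$ satisfy
\begin{equation}\label{EDI}
E(t)+\int_s^tD\le E(s),\qquad 0\le s\le t .
\end{equation}
This is the class produced by the usual regularization; see \cite{BRB}, and \cite[Theorem 3.1]{KZ} for the bound in $L^\infty((0,\infty)\times\R^d)$. Uniqueness of solutions is not needed. A \emph{steady state} is a uniformly continuous $f\ge0$ with $0<\int f\le1$ and $J[f]=0$.

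\begin{theorem}\label{main}
Let $d\ge1$ and assume {\bf (A1)}--{\bf (A4)}. There is exactly one steady state $\rho_\infty$ with mass $1$ and center of mass $0$, and every solution has the following properties.
\begin{enumerate}
\item[(i)] If $k\ge2$ and $\int|x|^k\rho_\ini<\infty$, then $\sup_{t\ge0}\int|x|^k\rho(t)<\infty$.
\item[(ii)] $\rho(t)\to\rho_\infty$ in $L^1\cap L^\infty$, and $E(t)\to E_\infty:=E[\rho_\infty]$.
\item[(iii)] If $\rho_\ini$ is compactly supported and $W'(r)\ge cr^{-\alpha}$ on $[1,\infty)$ for some $\alpha>0$, then $\supp\rho(t)$ stays in a fixed ball and
\begin{equation}\label{rate}
E(t)-E_\infty+\|\rho(t)-\rho_\infty\|_{L^1\cap L^\infty}\le Ce^{-ct}.
\end{equation}
\end{enumerate}
If $d=1$, $\rho_\ini$ is compactly supported, and $W'(r)\ge c(1+r)^{-\alpha}$ on $(0,\infty)$ with $\alpha<m$, then all of this holds without {\bf (A2)}.
\end{theorem}

Some comments are in order.
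\begin{enumerate}
\item {\bf (A2)} only forbids abrupt increases of the force. For $W\in C^2[1,\infty)$ it holds whenever $W'$ is eventually nonincreasing. Thus (i) and (ii) cover $1-e^{-r^2}$ and $1-e^{-r}$. Part (iii) covers $\log(1+r)$ and $1-(1+r)^{1-\alpha}$ for every $\alpha>1$.
\item The last sentence of the theorem covers the whole setting of \cite{Shu1}. It removes the symmetry and the energy threshold, and makes the rate exponential. The potentials of \cite{Deng2} satisfy {\bf (A2)} and the hypothesis of (iii) with $\alpha=1$. Unlike in \cite{Deng2}, our rate $c$ is not explicit.
\item The range $m>2$ is optimal. Let $1<m\le2$ and $W=\lambda(1-e^{-r^2})$. The $L^\infty$ bound on $\rho$ is uniform in $\lambda\le1$, so for small $\lambda$
\[
\frac{\rd}{\rd t}\int|x|^2\rho\ge\big(2d\|\rho\|_{L^\infty}^{m-2}-C\lambda\big)\int\rho^2\ge c\int\rho^2 .
\]
A bounded second moment would keep $\int\rho^2$ away from zero, a contradiction. Hence (i) fails.
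\end{enumerate}

\section{Notations and outline of the proof}

\subsection{Notations}

\begin{itemize}
\item We write $f(\Omega)=\int_\Omega f$. The constants $c,C$, and those implied by $\lesssim$, may depend on $d,m,W$, the solution, and the moment order $k$, but never on $t$.
\item The pressure is $p(f)=\frac m{m-1}f^{m-1}$. Its inverse is $P(q)=(\frac{m-1}mq_+)^{1/(m-1)}$.
\item Let $\theta=\frac1{d(m-1)+1}$ and $\beta_0=(d+1)\theta$. Since $m>2$, we have $\frac1{m-1}<\beta_0<1$. Fix $\beta\in(\frac1{m-1},\beta_0)$ and put
\[
\kappa_0=\frac{1-\beta}d,\qquad \kappa_1=\beta(m-1)-1>0,\qquad \kappa=\kappa_0-\kappa_1>0 .
\]
\end{itemize}
Integration by parts and symmetrization give, for compactly supported $f$ and Lipschitz $\zeta$,
\begin{equation}\label{virial}
\int f^m\dv\zeta=\frac12\iint(\zeta(x)-\zeta(y))\cdot\nabla W(x-y)f(x)f(y)-\int\zeta\cdot J[f].
\end{equation}
Similarly, for a solution,
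\begin{equation}\label{test}
\frac{\rd}{\rd t}\int\phi\rho=\int\rho^m\Delta\phi-\frac12\iint(\nabla\phi(x)-\nabla\phi(y))\cdot\nabla W(x-y)\rho(x)\rho(y).
\end{equation}
By truncation and Gr\"onwall's inequality, the finite moments of $\rho_\ini$ stay bounded on bounded time intervals. Mass and center of mass are conserved.

\subsection{Regularity}

Bounded nonnegative weak solutions of the porous medium equation with a bounded drift are H\"older continuous in the interior, with constants depending only on $d$, $m$ and the two bounds \cite[Theorem A]{HZ}. Since $|u|\le\|W'\|_{L^\infty}$, there is $\gamma\in(0,1)$ with $\sup_{t\ge1}\|\rho(t)\|_{C^\gamma(\R^d)}<\infty$. Put $\nu_0=1+d/\gamma$. For $f\ge0$ with bounded $C^\gamma$ norm we have $f\ge f(x)/2$ on the ball of radius $cf(x)^{1/\gamma}$ about $x$. Hence
\begin{equation}\label{holder}
f(B_r(x))\ge c\,r^df(x)^{\nu_0},\qquad 0<r\le1 .
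\end{equation}

\subsection{Outline of the moment estimate}

Fix $k\ge2$ as in Theorem \ref{main}(i). Two constants $L,K\ge2$, depending only on $d,m,W$, are fixed in Section 4. Two large constants $\Lambda,R$, depending on $k$ and $L$, are fixed in Section 5.1. Define
\[
\phi_0=\tfrac1k(\Lambda^2+|x|^2)^{k/2},\qquad \omega=(\Lambda^2+|x|^2)^{k/2-1},\qquad M(t)=\int\phi_0\rho .
\]
Then $\omega I\le\nabla^2\phi_0\le(k-1)\omega I$, $|\nabla\omega|\le k\omega/\Lambda$ and $\omega\lesssim\phi_0$. The long range attraction is measured by
\[
n(x)=\int_{|x-y|\ge R}|x-y|W'(|x-y|)\rho(y)\rd y,\qquad \cN(t)=\int\omega\rho n .
\]
We call $x$ \emph{irregular} at time $t$ if $\rho(x)>0$ and
\begin{equation}\label{irr}
\rho(x)>K\rho(B_{2R}(x))^\beta\qquad\text{or}\qquad \rho(B_L(x))\le9\rho\big(B_{2R}(x)\setminus B_L(x)\big).
\end{equation}
Steady states will turn out to have no irregular points. Put
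\[
\nu=6\nu_0,\qquad Y(t)=\int_{\{x\text{ irregular}\}}\omega\rho^{\nu+2}.
\]

\begin{proposition}\label{propY}
For every $\lambda>0$ and a.e.\ $t\ge1$, we have $Y\le\lambda\cN+C_\lambda DM$.
\end{proposition}

Next take a cutoff $0\le\eta\le1$, equal to $1$ on $B_{2R}$ and supported in $B_{3R}$, with $|\nabla\eta|+|\Delta\eta|\lesssim\eta^{1-\kappa/4}$. A high power of a standard cutoff will do. Fix an integer $j\ge2$ with
\[
\kappa_1(j+1)/(2\beta)\ge\nu+1,\qquad \kappa j/2-2\kappa_1\ge\nu+1 .
\]
For a regularization parameter $\iota\in(0,1)$ let
\[
A=\iota+\eta*\rho,\qquad \tau=KA^\beta,\qquad \sigma=(1-\tau/\rho)_+,\qquad X(t)=\int\omega A^{-2\kappa_1}\sigma^j\rho^m .
\]
Thus $X$ measures the pressure which is too high for the local mass $A$. No constant below depends on $\iota$.

\begin{proposition}\label{propPhi}
There is a locally Lipschitz function $\Phi$ on $[1,\infty)$ with $0\le\Phi\lesssim M$ and
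\[
(M+\Phi)'\le-c\cN+C(X+Y+\iota M).
\]
\end{proposition}

\begin{proposition}\label{propPsi}
There is a locally absolutely continuous function $\Psi$ on $[1,\infty)$ with $0\le\Psi\lesssim M$ such that, for every $\lambda>0$,
\[
\Psi'\le C\cN-\lambda^{-1}X+C_\lambda Y,
\]
where $C$ is independent of $\lambda$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\mathcal L=M+\Phi+\epsilon_0\Psi$, with $\epsilon_0$ so small that the term $\epsilon_0C\cN$ is absorbed by $-c\cN$. Choose $\lambda$ in Proposition \ref{propPsi} so as to absorb $CX$, and then apply Proposition \ref{propY}. We get
\[
\mathcal L'+c\cN\le C(D+\iota)\mathcal L,\qquad M\le\mathcal L\le CM .
\]
By \eqref{EDI}, $\int_0^\infty D\le E(0)$. Apply Gr\"onwall's inequality on $[1,T]$ and let $\iota\to0$. This gives
\begin{equation}\label{moment}
\sup_{t\ge1}M(t)+\int_1^\infty\cN\rd t<\infty. \qedhere
\end{equation}
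\end{proof}

\section{Steady and almost steady states}

Assumption {\bf (A2)} is not used in this section.

\subsection{Steady states}

We need a bound on the support which is uniform in the mass. The symmetry part of the next lemma is an infinitesimal form of the continuous Steiner symmetrization of \cite{CHVY}. We include it because we have no a priori information on moments.

\begin{lemma}\label{steady}
There is $L_0\ge1$, depending only on $d,m,W$, such that every steady state $f$ is, after a translation, radial and supported in $B_{L_0}$. Moreover $V=W*f$ satisfies $V'(r)>0$ for $r>0$, and $f=P(c_f-V)$ for a constant $c_f$.
\end{lemma}

\begin{proof}
Note that $f$ tends to $0$ at infinity, and $\nabla p(f)=-\nabla W*f$ on $\{f>0\}$. Fix a unit vector $e$. For $0<h<f(x)$, let $I$ be the component of $(x+\R e)\cap\{f>h\}$ containing $x$, and let $c(x,h)=c_I$ be the $e$-coordinate of its midpoint. Since $f=h$ at both ends of $I$, we have $\int_I\partial_eW*f=0$. Multiply by $\arctan c_I$, integrate over all lines and levels, and symmetrize:
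\[
\iint_{0<h<f(x)}\iint_{0<h'<f(y)}\big(\arctan c(x,h)-\arctan c(y,h')\big)\partial_eW(x-y)=0 .
\]
For two such intervals, $\int_I\int_{I'}\partial_eW(x-y)$ has the strict sign of $c_I-c_{I'}$. Indeed, $\partial_eW$ is odd in the $e$-coordinate and positive when that coordinate is positive, while $(x-y)\cdot e$ has a symmetric unimodal distribution centered at $c_I-c_{I'}$. So $c(x,h)$ is a.e.\ constant. Thus $f$ is symmetric about a hyperplane normal to $e$, and nonincreasing away from it. All these hyperplanes contain the barycenter of $\{f>\frac12\max f\}$. Therefore $f$ is radially nonincreasing about that point, which we take to be $0$.

Let $r>0$, and let $y^*$ be the reflection of $y$ in $\{y_1=r\}$. Then
\[
g(r):=(\partial_1W*f)(re_1)=\int_{y_1<r}\partial_1W(re_1-y)\big(f(y)-f(y^*)\big)\rd y>0 .
\]
For $r\ge2$, keeping only $y\in B_1((r-2)e_1)$ gives $g(r)\ge c\,(f(r-1)-f(r+1))$. Let $r_*\le\infty$ be the radius of the support. For $2\le r\le r_*-1$,
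\[
p(f(r))=\int_r^{r_*}g\ge c\Big(\int_{r-1}^{r+1}f-\int_{r_*-1}^{r_*}f\Big)\ge cf(r),
\]
where the last integral is read as $0$ if $r_*=\infty$. Hence $f(r)^{m-2}\ge c$. As the mass is at most $1$, this bounds $r_*$. The remaining claims follow from $V'=g>0$.
\end{proof}

For a continuous, compactly supported probability density $g$, define the height function $h_g$ on $(0,1)$ by $\int\min\{g,h_g(s)\}=s$. It is convex, $h_g'(s)=|\{g>h_g(s)\}|^{-1}$ a.e., and
\begin{equation}\label{layer}
\int\Gamma(g)\rd x=\int_0^1\Gamma'(h_g(s))\rd s\qquad\text{if }\Gamma\in C^1,\ \Gamma(0)=0 .
\end{equation}
Given radially nonincreasing $f_0,f_1$ of this kind, let $f_t$ be the radially nonincreasing density with height function $h_t=(1-t)h_{f_0}+th_{f_1}$. Delgadino, Yan and Yao \cite[Proposition 2.4 and Theorem 2.6]{DYY} prove that $t\mapsto\cI[f_t]$ is convex for every attractive potential. Convexity passes to limits, so smoothness of $W$ and strict monotonicity of the densities are not needed.

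\begin{lemma}\label{growth}
Let $f$ be a steady state of mass $1$, and let $g$ be a continuous, compactly supported probability density. Then
\[
E[g]-E[f]\ge c\int_0^1s^{(m-3)_+}(h_g-h_f)^2\rd s,
\]
where $c>0$ depends on $g$ only through an upper bound for $\|g\|_{L^\infty}$. In particular, $f$ is unique up to translation.
\end{lemma}

\begin{proof}
By the Riesz rearrangement inequality we may assume that $f_0=f$ and $f_1=g$ are radially nonincreasing. The density $f_t$ is the average over $s$ of the uniform probability densities on the balls of volume $1/h_t'(s)$. Therefore
\[
\|f_t-f\|_{L^1}\le2t\int_0^1\frac{|h_g'-h_f'|}{h_f'}\rd s\le Ct .
\]
Since $p(f)+V-c_f=(V-c_f)_+$, convexity of $\cS$ gives
\[
E[f_t]-E[f]\ge\int(V-c_f)_+(f_t-f)-C\|f_t-f\|_{L^1}^2\ge-Ct^2 .
\]
So $E[f_t]$ has nonnegative right derivative at $0$. By the convexity of $\cI[f_t]$ and \eqref{layer},
\[
E[g]-E[f]\ge m(m-2)\int_0^1(1-t)\int_0^1h_t^{m-3}(h_g-h_f)^2\rd s\rd t .
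\]
Finally, $c(1-t)s\le h_t(s)\le C$.
\end{proof}

\subsection{Almost steady states}

Set $L=2L_0+4$. The finite extinction argument in Step 3 below plays the role of the local clustering lemma of \cite{Shu1}.

\begin{lemma}\label{almost}
There is $C_0=C_0(d,m,W)$ with the following property. Let $f\ge0$ be supported in $B_{2R}$, with $f^m\in H^1$, mass $\mu\le1$ and $f(0)=\delta>0$. Suppose that $\epsilon:=\|J[f]\|_{L^1}\le c_1\delta^{2\nu_0}$, where $c_1>0$ is small in terms of $R$ and a bound for $\|f\|_{C^\gamma}$. Then
\[
\delta\le C_0\mu^{\beta_0},\qquad f(\R^d\setminus B_L)\le\mu/20 .
\]
\end{lemma}

\begin{proof}
By \eqref{holder}, $\mu\gtrsim\delta^{\nu_0}$, so $\epsilon/\mu^2\lesssim c_1$. We also have
\begin{equation}\label{grad}
|\nabla f^m|\le\|W'\|_{L^\infty}\mu f+|J[f]| .
\end{equation}

{\bf STEP 1}: the height. Let $g=\min\{f,\delta\}^m$, and take $r_0=c\delta^{1/\gamma}$ such that $f\ge\delta/2$ on $B_{r_0}$. Define $\ell>r_0$ by $|B_\ell|=2^{m+1}\mu/\delta$. The mean of $g$ is at least $2^{-m}\delta^m$ on $B_{r_0}$, and at most $2^{-m-1}\delta^m$ on $B_\ell$. The $r$-derivative of the mean over $B_r$ is bounded by the mean of $|\nabla g|$. Hence, for small $c_1$,
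\[
2^{-m-1}\delta^m\le\ell\big(\|W'\|_{L^\infty}\mu\delta+\epsilon/|B_{r_0}|\big)\le(\|W'\|_{L^\infty}+1)\ell\mu\delta .
\]
Inserting the value of $\ell$ gives $\delta\le C_0\mu^{\beta_0}$.

{\bf STEP 2}: a dominant cluster. Let $H$ be a half-space or $\R^d$, and put $G=f(H)$. Tile $H$ by cubes of side $\ell$. On each cube apply the Poincar\'e inequality to $f^m$ about its median, noting that the median of $f$ is at most twice its mean. By \eqref{grad},
\[
\int_Hf^m\lesssim\ell(\mu G+\epsilon)+\ell^{-d(m-1)}G^m .
\]
The choice $\ell=(G^{m-1}/\mu)^\theta\le1$ gives
\begin{equation}\label{half}
\int_Hf^m\lesssim\mu G\,(G^{m-1}/\mu)^\theta+\epsilon .
\end{equation}
We claim that for any fixed $\eta_0\in(0,\frac1{20}]$, if $c_1$ is small, there is a point $b$ with
\begin{equation}\label{dom}
f(\R^d\setminus B_{L_0}(b))\le\eta_0\mu .
\end{equation}
Indeed, \eqref{virial} with $\zeta=x$ and \eqref{half} with $H=\R^d$ give
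\[
\iint_{|x-y|\ge1}f(x)f(y)\lesssim\mu^{2+(m-2)\theta}+\epsilon .
\]
This proves \eqref{dom} when $\mu$ is below some $\mu_0>0$. For $\mu\ge\mu_0$, a sequence of counterexamples with $c_1\to0$ would have a subsequence converging uniformly to a steady state. That contradicts Lemma \ref{steady}.

{\bf STEP 3}: no satellites. Fix a unit vector $e$ and put
\[
U(s)=\mu^{-1}\int((x-b)\cdot e-s)_+f\rd x .
\]
Then $0\le-U'\le\eta_0$ for $s\ge L_0$. For $s\ge L_0+1$, use \eqref{virial} with $\zeta=((x-b)\cdot e-s)_+e$. The integrand of the double integral is nonnegative, and the pairs with one point in $B_{L_0}(b)$ contribute at least $c\mu^2U(s)$. Together with \eqref{half}, this gives
\[
U\le C_1(-U')^{1+\theta}+C_1\epsilon/\mu^2\qquad(s\ge L_0+1),
\]
with $C_1$ independent of $\eta_0$.

Suppose that $U(L_0+2)>2C_1\epsilon/\mu^2$. Then $0<U\le2C_1(-U')^{1+\theta}$ on $[L_0+1,L_0+2]$. So $U^{\theta/(1+\theta)}$ decreases there at a rate at least $c$, although $U(L_0+1)\le2C_1\eta_0^{1+\theta}$. This is impossible once $\eta_0$ is fixed small enough. Therefore
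\[
\mu U(L_0+2)\lesssim\epsilon/\mu\lesssim c_1\delta^{\nu_0}.
\]
If $|b|\ge L_0+4$, the choice $e=-b/|b|$ gives $\mu U(L_0+2)\ge f(B_1)\gtrsim\delta^{\nu_0}$. For small $c_1$ this is a contradiction. So $B_{L_0}(b)\subset B_L$, and \eqref{dom} finishes the proof.
\end{proof}

We now fix $K=2+C_0$.

\begin{proof}[Proof of Proposition \ref{propY}]
Let $x_0$ be irregular at a time $t\ge1$, and put $\delta=\rho(x_0)$ and $N(x_0)=\int_{B_{2R}(x_0)}\rho n$. Translate so that $x_0=0$. We prove two claims.

\emph{Claim 1: $\delta^\nu\lesssim D+N(x_0)$.} By \eqref{holder} and the definition of $n$,
\[
\mu':=\rho(B_{3R}\setminus B_{R+1})\lesssim\delta^{-\nu_0}N(x_0).
\]
Let $f=\chi\rho$, where $\chi$ is a smooth cutoff equal to $1$ on $B_{R+1}$ and supported in $B_{R+2}$. Then
\[
J[f]=\chi^mJ[\rho]+\rho^m\nabla\chi^m+(\chi-\chi^m)\rho\,\nabla W*\rho-f\,\nabla W*(\rho-f).
\]
On $B_{R+2}$ we have $|\nabla W*(\rho-f)|\lesssim\mu'+n$. Thus
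\[
\|J[f]\|_{L^1}\lesssim\sqrt D+\mu'+N(x_0).
\]
Suppose that $\sqrt D+N(x_0)\le c\delta^{3\nu_0}$ with $c$ small. Then Lemma \ref{almost} applies to $f$, and $\mu'\le\mu/20$ for $\mu=\int f$. Hence
\[
\delta\le C_0\mu^{\beta_0}<K\rho(B_{2R})^\beta,\qquad \rho(B_L)\ge\tfrac{19}{20}\mu,\qquad \rho(B_{2R}\setminus B_L)\le\tfrac1{10}\mu .
\]
This contradicts \eqref{irr}. Since $\delta$ is bounded, the claim follows.

\emph{Claim 2: if $\delta\ge\delta_0>0$, then $D\ge c(\delta_0)>0$.} Otherwise there are translated time slices $\rho_i$ which are irregular at $0$, with $\rho_i(0)\ge\delta_0$ and $D[\rho_i]\to0$. Along a subsequence $\rho_i\to f$ locally uniformly.

We check that $\nabla W*\rho_i\to\nabla W*f$ weakly-$*$ in $L^\infty$. If $W$ is bounded, this holds because $(W-W(\infty))*\rho_i$ converges pointwise and boundedly to $(W-W(\infty))*f$. If $W$ is unbounded, the bounds $\cI[\rho_i]\le E(0)$ and $\rho_i(B_1)\ge c$ make $\{\rho_i\}$ tight, so $\rho_i\to f$ in $L^1$.

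So $f$ is a steady state with $f(0)\ge\delta_0$. By Lemmas \ref{steady} and \ref{almost}, $\supp f\subset B_L$ and $f(0)<K(\int f)^\beta$. Both alternatives in \eqref{irr} then fail for large $i$, a contradiction.

The two claims give $\rho(x)^{\nu+1}\le C\delta_0N(x)+C(\delta_0)D$ at every irregular point $x$. Multiply by $\omega\rho$ and integrate. Since $\int\omega\rho N\lesssim\cN$ by Fubini's theorem, it remains to take $\delta_0$ small.
\end{proof}

\section{Uniform estimate of the moments}

\subsection{Flattening the weight on clusters}

The functional $\Phi$ is a truncated version of the quantization, or $k$-means, functional \cite{GL}. Taking a supremum over the positions of the clusters spares us from following their motion.

Let $a=(20kL)^2$ and $R_1=\sqrt{6a}$. Fix $\Lambda$ so large that $\omega(x)\le1.1\,\omega(y)$ whenever $|x-y|\le4R_1$. The convex function
\[
b_z(x)=\frac{\phi_0(x)-\phi_0(z)-\nabla\phi_0(z)\cdot(x-z)}{\omega(z)}
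\]
satisfies, for $|x-z|\le4R_1$,
\begin{equation}\label{breg}
\tfrac13|x-z|^2\le b_z(x)\le k|x-z|^2,\qquad |\nabla b_z(x)|\le2k|x-z| .
\end{equation}
In particular $\{b_z<2a\}\subset B_{R_1}(z)$. Let
\[
s_0(b)=\min\{1,(b/a-1)_+\},\qquad Q(b)=\int_b^\infty(1-s_0^j).
\]
Then $Q$ is nonincreasing, $Q(0)\le2a$, $Q(b)=Q(0)-b$ on $[0,a]$, and $Q=0$ on $[2a,\infty)$.

Call $Z\subset\R^d$ \emph{admissible} if its points are at mutual distance at least $3R_1$. Put
\[
\phi_Z=\phi_0+\sum_{z\in Z}\omega(z)Q(b_z),\qquad \Phi(t)=\sup_{Z\text{ admissible}}\int(\phi_Z-\phi_0)\rho(t).
\]
The summands have disjoint supports. Let $s(x)=\inf_{z\in Z}s_0(b_z(x))$, with $s=1$ if $Z$ is empty. This function is Lipschitz, uniformly in $Z$. On $B_{R_1}(z)$,
\[
\nabla^2\phi_Z=s^j\nabla^2\phi_0+\omega(z)(s_0^j)'(b_z)\,\nabla b_z\otimes\nabla b_z .
\]
Hence $\phi_Z\in C^{1,1}_{\rm loc}$ is convex, and
\begin{equation}\label{hess}
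\nabla^2\phi_Z\ge s^j\omega I,\qquad \Delta\phi_Z\lesssim s^{j-1}\omega,\qquad |\nabla\phi_Z-\nabla\phi_0|\le C(k)R_1\omega .
\end{equation}
If $|x|\ge|y|$, then $\omega\ge c(k)\omega(x)$ on the first quarter of the segment from $x$ to $y$. So for all $x,y$,
\[
(\nabla\phi_0(x)-\nabla\phi_0(y))\cdot(x-y)\ge c(k)(\omega(x)+\omega(y))|x-y|^2 .
\]
We can therefore fix $R\ge4R_1+d$, depending only on $d,k,L$, such that
\begin{equation}\label{far}
(\nabla\phi_Z(x)-\nabla\phi_Z(y))\cdot(x-y)\ge c\,\omega(x)|x-y|^2\qquad\text{if }|x-y|\ge R .
\end{equation}
Also, $s\ge s(x)/2$ within distance $cs(x)$ of $x$. Integrating \eqref{hess} along the segment gives
\begin{equation}\label{near}
(\nabla\phi_Z(x)-\nabla\phi_Z(y))\cdot(x-y)\ge c\,\omega(x)s(x)^{j+1}|x-y|\qquad\text{if }|x-y|\ge L .
\end{equation}

The supremum defining $\Phi$ is attained, because admissible sets are compact under local convergence and $\omega\rho$ is integrable. A maximizer flattens every isolated cluster, in the following sense.

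\begin{lemma}\label{opt}
If $Z$ is a maximizer and $s(x)>0$, then
\[
\rho(B_L(x))\le9\rho\big(B_{4R_1}(x)\setminus B_L(x)\big).
\]
\end{lemma}

\begin{proof}
Write the claim as $\mu_1\le9\mu_2$. We have $b_z(x)>a$ for all $z\in Z$. By \eqref{breg} and $4kR_1L\le a/2$, it follows that $b_z\ge a/2$ on $B_L(x)$. On the other hand, $b_x\le a/10$ on $B_L(x)$. Remove from $Z$ all points within distance $3R_1$ of $x$, and add $x$. The new set is admissible, so maximality gives
\[
\big(Q(0)-\tfrac a{10}\big)\mu_1\le1.1\Big[\big(Q(0)-\tfrac a2\big)\mu_1+Q(0)\mu_2\Big].
\]
As $Q(0)\le2a$, we get $0.25\,\mu_1\le2.2\,\mu_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propPhi}]
Clearly $0\le\Phi\lesssim M$. The functions $t\mapsto\int\phi_Z\rho(t)$ are $C^1$ and locally Lipschitz uniformly in $Z$. So their supremum $M+\Phi$ is locally Lipschitz. At a point of differentiability its derivative is given by \eqref{test} with $\phi=\phi_Z$, for a maximizer $Z$ at that time.

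The integrand of the double integral in \eqref{test} is nonnegative. Use \eqref{far}, and use \eqref{near} for $L\le|x-y|\le3R$ together with Lemma \ref{opt}. With $\bar A(x)=\rho(B_{3R}(x))$, we get
\[
(M+\Phi)'\le C\int\omega s^{j-1}\rho^m-c\cN-c\int\omega s^{j+1}\rho\bar A .
\]
The set $\{\rho>2\tau\}$ contributes at most $CX$ to the first term. On its complement,
\[
\rho^{m-1}=\rho^{\kappa_1/\beta}\rho^{1/\beta}\lesssim\rho^{\kappa_1/\beta}(\bar A+\iota).
\]
By Young's inequality and the choice of $j$,
\[
C\rho^{\kappa_1/\beta}s^{j-1}\le cs^{j+1}+C'\rho^{\nu+1}\mathbf 1_{\{s>0\}} .
\]
Points with $s>0$ and $\rho>0$ are irregular by Lemma \ref{opt}. So what remains is at most $C(Y+\iota M)$.
\end{proof}

\subsection{Controlling the excess pressure}

\begin{proof}[Proof of Proposition \ref{propPsi}]
Let $G$ vanish on $[0,1]$, with $G'(1)=0$ and $G''(y)=(1-1/y)^j/y$ for $y>1$. Define
\[
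F(\rho,A)=A^\kappa\tau\,G(\rho/\tau),\qquad \Psi(t)=\int\omega F(\rho,A)\rd x .
\]
On $\{\sigma>0\}$ we have
\begin{equation}\label{exc}
A\lesssim\rho,\qquad A\le A^{-\kappa_1}\rho^{m-1},\qquad 1+\log(\rho/\tau)\lesssim A^{-\kappa/4}.
\end{equation}
Since $G'(y)\le(1-1/y)_+^j\log y$ for $y\ge1$, and $G\le yG'$, it follows that $F_{\rho\rho}=A^\kappa\sigma^j/\rho$ and
\begin{equation}\label{F}
F+\rho F_\rho+A|F_A|+\rho A|F_{\rho A}|\lesssim A^{3\kappa/4}\sigma^j\rho .
\end{equation}
In particular $0\le\Psi\lesssim M$. By H\"older's inequality and the definitions,
\begin{equation}\label{A}
(|\nabla\eta|+|\Delta\eta|)*\rho\lesssim A^{1-\kappa/4},\qquad |u|\lesssim A+n .
\end{equation}
On bounded time intervals $F$ is supported in the compact set $\{\rho\ge K\iota^\beta\}$, where the equation is nondegenerate, and $A$ is Lipschitz. So the usual chain rule gives
\[
\Psi'=\int(\rho u-\nabla\rho^m)\cdot\nabla(\omega F_\rho)+\int\omega F_A\,\partial_tA .
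\]
By \eqref{F} and \eqref{A},
\[
\nabla(\omega F_\rho)=\omega F_{\rho\rho}\nabla\rho+O(\omega A^{\kappa/2}\sigma^j).
\]
Put $\cG=\int\omega A^\kappa\sigma^j\rho^{m-2}|\nabla\rho|^2$.

{\bf STEP 1}: diffusion. By Young's inequality, the term with $\nabla\rho^m$ is at most
\[
-m\cG+C\int\omega A^{\kappa/2}\sigma^j\rho^{m-1}|\nabla\rho|\le-\frac m2\cG+CX .
\]

{\bf STEP 2}: drift. The $O$-term contributes at most $C\int\omega\sigma^j\rho(A+n)\lesssim X+\cN$, by \eqref{exc}. For the main term write $u=u_1+u_2$, where $u_1=-(\chi\nabla W)*\rho$ and $\chi$ is a radial cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$. Then $|u_1|\lesssim A$, so \eqref{exc} gives
\[
\int\omega A^\kappa\sigma^ju_1\cdot\nabla\rho\le\frac m4\cG+C\int\omega\sigma^jA^2\rho^{2-m}\le\frac m4\cG+CX .
\]
Next, $|u_2|\le n$, and $-\dv u_2\le Cn$ by {\bf (A2)}. This is the only use of {\bf (A2)}. The function $\Pi=\rho F_\rho-F$ satisfies $\Pi_\rho=\rho F_{\rho\rho}$, $0\le\Pi\lesssim\rho$ and $|\Pi_A\nabla A|\lesssim\rho$. Hence
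\[
\int\omega\rho F_{\rho\rho}\,u_2\cdot\nabla\rho=-\int\Pi\dv(\omega u_2)-\int\omega\Pi_A\nabla A\cdot u_2\le C\cN .
\]

{\bf STEP 3}: variation of the threshold. Let $\tilde\eta=|\nabla\eta|+|\Delta\eta|$. Since $\rho^{m-1}\lesssim A$ on $\{\rho\le2\tau\}$, the equation gives
\[
|\partial_tA|\le\tilde\eta*(\rho^m+\rho|u|)\lesssim\tilde\eta*(\sigma^j\rho^m+\rho n)+\tilde\eta*(\rho A).
\]
On any unit cube $\mathsf Q$ we have $A\ge\rho(\mathsf Q)$. Thus $\int_{B_{3R}(y)}\rho/A\lesssim1$ for all $y$. As $|F_A|\lesssim\rho/A$, Fubini's theorem bounds the contribution of the first convolution by $C(X+\cN)$.

For the second, note that $A(y)\le\iota+\rho(B_{6R}(x))\lesssim A(x)+n(x)$ when $|x-y|\le3R$. So $\tilde\eta*(\rho A)\lesssim A^{1-\kappa/4}(A+n)$. By \eqref{F} and \eqref{exc}, this too contributes at most $C(X+\cN)$. Altogether,
\begin{equation}\label{Psi}
\Psi'\le-\frac m4\cG+C(X+\cN).
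\end{equation}

{\bf STEP 4}: the excess set is sparse. Let $g=A^{\kappa/2}\rho^{m/2}\sigma^{(j+2)/2}$. By \eqref{A},
\[
|\nabla g|^2\lesssim A^\kappa\sigma^j\rho^{m-2}|\nabla\rho|^2+\sigma^j\rho^m .
\]
In a unit cube $\mathsf Q$ of mass $\mu>0$, the set $\{g>0\}$ lies in $\{\rho>K\mu^\beta\}$. Its measure is at most $\mu^{1-\beta}/K\le\frac12$. The Sobolev--Poincar\'e inequality then gives
\[
\int_{\mathsf Q}g^2\lesssim\mu^{2\kappa_0}\int_{\mathsf Q}|\nabla g|^2 .
\]
Use $A\ge\mu$ on $\mathsf Q$ and sum over the cubes:
\[
X_1:=\int\omega A^{-2\kappa_1-\kappa}\sigma^{j+2}\rho^m=\int\omega A^{-2\kappa_0}g^2\lesssim\cG+X .
\]
For any $\lambda>0$ we have
\[
\sigma^j\le\lambda A^{-\kappa}\sigma^{j+2}+C_\lambda A^{\kappa j/2}\mathbf 1_{\{\sigma>0\}} .
\]
Points with $\sigma>0$ are irregular. So \eqref{exc} and the choice of $j$ give $X\le\lambda X_1+C_\lambda Y$. For small $\lambda$ it follows that $X\le C\lambda\cG+C_\lambda Y$. Inserting this in \eqref{Psi} proves the proposition.
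\end{proof}

\section{Quantitative energy dissipation rate estimate}

Let $\rho_\infty=P(q_\infty)$ be the centered steady state of mass $1$, where $q_\infty=c_\infty-V_\infty$ and $V_\infty=W*\rho_\infty$. We prove a local form, for bounded forces, of the gradient inequality proposed in \cite{Deng1}. It requires no regularity of the free boundary and does not use {\bf (A2)}.

\begin{proposition}\label{loj}
Let $R_*>L_0+1$. There are $c,\delta>0$ such that
\[
D[\rho]\ge c\,(E[\rho]-E_\infty)
\]
for every continuous probability density $\rho$ supported in $B_{R_*}$ with $\rho^m\in H^1$, $\int x\rho=0$ and $\|\rho-\rho_\infty\|_{L^\infty}\le\delta$.
\end{proposition}

\begin{proof}
{\bf STEP 1}: the frozen potential. Let $V=W*\rho$. For small $\delta$, $V$ is close to $V_\infty$ in $W^{1,\infty}(\R^d)$. Fix a ball $B_{r_0}$ on which $\rho_\infty$ is bounded below. Let $\bar c$ be the mean of $p(\rho)+V$ on $B_{r_0}$, and put
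\[
q=\bar c-V,\qquad \hat\rho=P(q).
\]
For small $\delta$, both $\rho$ and $q$ are bounded below on $B_{r_0}$, $\supp\hat\rho\subset B_{R_*}$, and $\partial_rV\ge c$ on $B_{R_*}\setminus B_{r_0}$. As in the entropy method \cite{CJMTU}, consider the relative entropy
\[
w(\rho,q)=\frac{\rho^m}{m-1}-q\rho+P(q)^m\ge0,\qquad H=\int w(\rho,q)\rd x .
\]
For $q>0$ we have $w\gtrsim(\rho-\hat\rho)^2(\rho+\hat\rho)^{m-2}$. For $q\le0$ we have $w=\frac{\rho^m}{m-1}+|q|\rho$. In both cases
\begin{equation}\label{w}
w\gtrsim\rho\,(p(\rho)-q)^2,\qquad w\gtrsim(\rho-\hat\rho)^2|q|^{\frac{m-2}{m-1}} .
\end{equation}
The function $\Theta=\int_q^{p(\rho)}(s-q)P(s)\rd s$ is supported in $B_{R_*}$, and direct differentiation gives
\[
\nabla\Theta=(p(\rho)-q)J[\rho]-w\nabla V .
\]
Test this against $\zeta=x/\max\{|x|,r_0\}^d$, whose divergence vanishes outside $B_{r_0}$. On $B_{r_0}$ we have $w+\Theta\lesssim(p(\rho)-q)^2$, and the integral of the right side is at most $CD[\rho]$ by the Poincar\'e inequality. Using \eqref{w} we obtain $H\lesssim D[\rho]+\sqrt{D[\rho]H}$.

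The lower bound on $\partial_rV$ also gives $\int_{B_{R_*}}|q|^{-\frac{m-2}{m-1}}\le C$. Hence
\begin{equation}\label{H}
\|\rho-\hat\rho\|_{L^1}^2\lesssim H\lesssim D[\rho].
\end{equation}
Finally, expanding the quadratic functional $\cI$ gives
\begin{equation}\label{id}
E[\rho]-E_\infty=H-\int w(\rho_\infty,q)-\cI[\rho-\rho_\infty].
\end{equation}

{\bf STEP 2}: linearization. Suppose that the proposition fails. Then there are $\rho_i\to\rho_\infty$ uniformly with $E[\rho_i]>E_\infty$ and $D[\rho_i]=o(E[\rho_i]-E_\infty)$. Let
\[
\epsilon_i=\|\rho_i-\rho_\infty\|_{L^1}+|\bar c_i-c_\infty|\to0 .
\]
By \eqref{H} and \eqref{id}, $E[\rho_i]-E_\infty\lesssim\epsilon_i^2$. Therefore $H_i=o(\epsilon_i^2)$ and $\|\rho_i-\hat\rho_i\|_{L^1}=o(\epsilon_i)$.

Along a subsequence, $(\bar c_i-c_\infty)/\epsilon_i\to c'$, and the uniformly Lipschitz functions $(q_i-q_\infty)/\epsilon_i$ converge uniformly on $B_{R_*}$ to some $\psi$. Since $|P(q+t)-P(q)|\lesssim|t|\,|q|^{-\frac{m-2}{m-1}}$, dominated convergence shows that $(\rho_i-\rho_\infty)/\epsilon_i\to f$ in $L^1$, where
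\begin{equation}\label{lin}
f=P'(q_\infty)\psi,\qquad \psi=c'-W*f,\qquad \int f=0,\qquad \int xf=0,
\end{equation}
and $\|f\|_{L^1}+|c'|=1$. If $f=0$, then \eqref{lin} gives $c'=0$. So $f\ne0$.

By Fatou's lemma and \eqref{lin},
\[
\liminf_{i\to\infty}\epsilon_i^{-2}\int w(\rho_\infty,q_i)\ge\frac12\int P'(q_\infty)\psi^2=-\cI[f].
\]
Thus \eqref{id} improves to
\begin{equation}\label{small}
E[\rho_i]-E_\infty=o(\epsilon_i^2).
\end{equation}

{\bf STEP 3}: $f$ is radial. We use a Perron--Frobenius argument, in the spirit of \cite{BDF}. Fix a unit vector $e$, let $\Omega=\{x\cdot e>0\}$, and let $x^*$ be the reflection of $x$ in $\partial\Omega$. The operator
\[
Tg(x)=\int_\Omega\big(W(x-y^*)-W(x-y)\big)g(y)\rd y
\]
has a symmetric, strictly positive kernel on $\Omega$. Both $f^o(x)=f(x)-f(x^*)$ and $g_0=-\partial_e\rho_\infty$ solve $g=P'(q_\infty)Tg$ in $\Omega$. Moreover $g_0>0$ on $\Omega\cap\{\rho_\infty>0\}$. Therefore
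\[
\int_\Omega|f^o|\,Tg_0=\int_\Omega g_0|Tf^o|\le\int_\Omega g_0T|f^o|=\int_\Omega|f^o|\,Tg_0 .
\]
Equality forces $f^o$ to have one sign in $\Omega$. Since $\int_\Omega(x\cdot e)f^o=\int(x\cdot e)f=0$, we get $f^o=0$.

{\bf STEP 4}: $f=0$. Let $\Gamma$ be smooth and vanish near $0$. Since $h_g(s)\le s\|g\|_{L^\infty}$, small values of $s$ do not contribute to \eqref{layer}. By Lemma \ref{growth} and \eqref{small},
\[
\Big|\int\big(\Gamma(\rho_i)-\Gamma(\rho_\infty)\big)\Big|\le C_\Gamma(E[\rho_i]-E_\infty)^{1/2}=o(\epsilon_i).
\]
Hence $\int\Gamma'(\rho_\infty)f=0$ for all such $\Gamma$. Now $f$ is radial and vanishes outside $\supp\rho_\infty$, and $\rho_\infty$ is strictly radially decreasing on its support. So $f=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

Part (i) was proved in Section 3. We will use the following consequence of \eqref{eq}, valid for Lipschitz $\psi$:
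\begin{equation}\label{move}
\Big|\int\psi\,(\rho(t)-\rho(s))\Big|\le\|\nabla\psi\|_{L^\infty}\int_s^t\sqrt D .
\end{equation}

{\bf STEP 1}: convergence. By the second moment bound and the H\"older estimate, $\{\rho(t)\}_{t\ge1}$ is precompact in $L^1((1+|x|)\rd x)\cap L^\infty$. Let $t_i\to\infty$ and $\rho(t_i)\to f$. Since $D$ is integrable, there are $t_i'\in[t_i,t_i+1]$ with $D(t_i')\to0$. By \eqref{move}, also $\rho(t_i')\to f$. So $f$ is a steady state with mass $1$ and center of mass $0$. It is unique by Lemma \ref{growth}. This proves the existence and uniqueness of $\rho_\infty$, and (ii).

\medskip
{\bf STEP 2}: the support, under the hypotheses of (iii). Outside $\supp\rho_\ini$, extending $\rho$ by zero to negative times gives a weak solution. So for large $|x|$, the H\"older estimate and \eqref{holder} hold for all $t\ge0$. All moments are bounded by (i), and therefore
\[
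\rho(t,x)\le C_k|x|^{-k}\qquad\text{for every }k\text{ and large }|x| .
\]
Half of the mass stays in a fixed ball, and mass at a point $y$ with $|y|\le|x|$ cannot pull $x$ outward. Hence, for large $|x|$,
\[
u\cdot\frac x{|x|}\le-c|x|^{-\alpha}+C_k|x|^{-k}\le-c'|x|^{-\alpha},\qquad n(x)\ge c|x|^{-\alpha}.
\]

We now run a De Giorgi iteration. For large $r$ put $r_i=r+1-2^{-i}$, $\delta_i=2^{-i-2}$, and
\[
I_i=\int_0^\infty\int_{|x|\ge r_i}|x|^{-\alpha}\rho,\qquad S_i=\sup_{t\ge0,\ |x|\ge r_i}\rho,\qquad Z_i=I_i+S_i^{\nu_0}.
\]
By \eqref{moment} with $k=2$, $Z_0$ is bounded uniformly in $r$. Test \eqref{eq} with $\psi(|x|)$, where $\psi=0$ on $[0,r_i]$ and $\psi''=\delta_i^{-1}\mathbf 1_{[r_i,r_i+\delta_i]}$. The term $(d-1)\rho^m\psi'/|x|$ is absorbed by the drift when $r$ is large. We get
\[
\sup_t\int\psi\rho+I_{i+1}\lesssim2^ir^\alpha S_i^{m-1}I_i .
\]
If $|x|\ge r_{i+1}$, then $\psi\ge\delta_i/2$ on $B_{\delta_i}(x)$. So \eqref{holder} gives
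\[
Z_{i+1}\le C^{i+1}\,r^\alpha S_0^{m-2}\,Z_i^{1+1/\nu_0},
\]
with $C$ independent of $r$. Since $r^\alpha S_0^{m-2}\to0$ as $r\to\infty$, this recursion forces $Z_i\to0$ for large $r$. Thus $\supp\rho(t)\subset\overline{B_{r+1}}$ for all $t$.

\medskip
{\bf STEP 3}: the support when $d=1$ and $\alpha<m$, without {\bf (A2)}. We compare with a steady state of a linear potential, in the spirit of \cite{KY}. Let $U(t,x)=\int(y-x)_+\rho(t,y)\rd y$ and $G=-\partial_xU$. Then
\[
\partial_tU=\rho^m-\iint_{y<x<z}W'(z-y)\rho(y)\rho(z).
\]
For large $r$ put $\lambda=c(2r+3)^{-\alpha}$, so that $W'\ge\lambda$ on $(0,2r+2]$. Let $\bar\rho$ be the even probability density with connected support whose right tail mass $\bar G$ satisfies $\bar\rho^m=\lambda\bar G(1-\bar G)$. Define $\bar U$ from $\bar\rho$ as above.

The support of $\bar\rho$ has radius $C_m\lambda^{-1/m}$. This is less than $r$ for large $r$, because $\alpha<m$. Also $\bar\rho\le\lambda^{1/m}$, so $\bar U\to\infty$ locally uniformly as $r\to\infty$. Outside the convex hull of $\supp\rho_\ini$ we have $U(0,x)=(-x)_+\le\bar U(x)$. Thus $U(0,\cdot)\le\bar U$ for large $r$.

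The function $y(t)=\sup_x(U-\bar U)\ge0$ is Lipschitz, and $y(0)=0$. The mass of $\rho$ on each side of $[-r-1,r+1]$ is at most $y$. If $y>0$, the supremum is attained, and at that point $G=\bar G$ and $\rho\le\bar\rho$. There
\[
\partial_tU\le\bar\rho^m-\lambda(\bar G-y)_+(1-\bar G-y)_+\le\lambda y .
\]
So $y'\le\lambda y$ a.e., and $y\equiv0$. Hence $\supp\rho(t)\subset[-r,r]$. This gives (i), and Step 1 gives (ii).

\medskip
{\bf STEP 4}: the rate. In both cases the support stays bounded. By (ii), Proposition \ref{loj} applies to $\rho(t)$ for a.e.\ large $t$. Then \eqref{EDI} gives
\[
(1+c)(E(t+1)-E_\infty)\le E(t)-E_\infty ,
\]
so the energy converges exponentially. Since $\int_t^{t+1}\sqrt D\le(E(t)-E_\infty)^{1/2}$, we also have $\int_t^\infty\sqrt D\le Ce^{-ct}$. Take for $\psi$ in \eqref{move} a mollifier of width $\ell$. The H\"older estimate yields
\[
\|\rho(t)-\rho_\infty\|_{L^\infty}\lesssim\ell^\gamma+\ell^{-d-1}e^{-ct}.
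\]
Optimizing in $\ell$ and using the bounded support proves \eqref{rate}. \qed

\section{Conclusion}

For $m>2$ and bounded attraction forces satisfying {\bf (A2)}, equilibration holds in every dimension, without symmetry or energy restrictions. This answers the questions in \cite{Shu1} on higher dimensions and on removing those restrictions. Three points are not settled here.
\begin{itemize}
\item For forces decaying faster than every power, such as the Gaussian one, we obtain convergence but no rate. By Step 4 of Section 7, a uniform bound on the support would give \eqref{rate}.
\item Assumption {\bf (A2)} enters through a single integration by parts. We do not know whether it can always be dropped.
\item Unbounded forces, including the Newtonian one for $d\ge3$, are not covered. The pressure in a small cluster then need not be small compared with its mass, and our argument relies on that smallness.
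\end{itemize}

\begin{thebibliography}{99}
\bibitem{Bed} J.~Bedrossian. Global minimizers for free energies of subcritical aggregation equations with degenerate diffusion. {\em Appl. Math. Lett.}, 24:1927--1932, 2011.
\bibitem{BRB} J.~Bedrossian, N.~Rodr\'iguez, and A.~L. Bertozzi. Local and global well-posedness for aggregation equations and Patlak--Keller--Segel models with degenerate diffusion. {\em Nonlinearity}, 24:1683--1714, 2011.
\bibitem{BDF} M.~Burger, M.~Di Francesco, and M.~Franek. Stationary states of quadratic diffusion equations with long-range attraction. {\em Commun. Math. Sci.}, 11:709--738, 2013.
\bibitem{CHVY} J.~A. Carrillo, S.~Hittmeir, B.~Volzone, and Y.~Yao. Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics. {\em Invent. Math.}, 218:889--977, 2019.
\bibitem{CJMTU} J.~A. Carrillo, A.~J\"ungel, P.~A. Markowich, G.~Toscani, and A.~Unterreiter. Entropy dissipation methods for degenerate parabolic problems and generalized Sobolev inequalities. {\em Monatsh. Math.}, 133:1--82, 2001.
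\bibitem{DYY} M.~G. Delgadino, X.~Yan, and Y.~Yao. Uniqueness and nonuniqueness of steady states of aggregation-diffusion equations. {\em Comm. Pure Appl. Math.}, 75:3--59, 2022. arXiv:1908.09782.
\bibitem{Deng1} Y.~Deng. Quantitative stability of aggregation-diffusion under local attraction. arXiv:2610.07264, 2026.
\bibitem{Deng2} Y.~Deng. Sharp quantitative convergence of compactly supported aggregation-diffusion. arXiv:2610.29000, 2026.
\bibitem{GL} S.~Graf and H.~Luschgy. {\em Foundations of Quantization for Probability Distributions}. Springer, 2000.
\bibitem{HZ} S.~Hwang and Y.~P. Zhang. Continuity results for degenerate diffusion equations with $L^p_tL^q_x$ drifts. {\em Nonlinear Anal.}, 211, 2021. arXiv:1906.04961.
\bibitem{KY} I.~Kim and Y.~Yao. The Patlak--Keller--Segel model and its variations: properties of solutions via maximum principle. {\em SIAM J. Math. Anal.}, 44:568--602, 2012.
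\bibitem{KZ} I.~Kim and Y.~P. Zhang. Regularity properties of degenerate diffusion equations with drifts. {\em SIAM J. Math. Anal.}, 50:4371--4406, 2018.
\bibitem{Shu1} R.~Shu. Equilibration of aggregation-diffusion equations with weak interaction forces. arXiv:2003.04230, 2020.
\bibitem{Shu2} R.~Shu. Tightness of radially-symmetric solutions to 2D aggregation-diffusion equations with weak interaction forces. arXiv:2006.01955, 2020.
\end{thebibliography}

\end{document}
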